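# Stevens' conjecture on simple surface singularities, and the non-existence of rigid normal surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stevens' conjecture: a normal complex surface singularity is simple if and only if it is rational and its graph is obtained from that of a rational double or triple point by making weights more negative. We also show that the semi-universal base of every normal surface singularity has positive dimension. In particular, there are no rigid normal surface singularities.

## 1. Introduction

A *singularity* will mean the germ $(X,0)$ of a normal complex surface at a singular point. It is *simple* if the fibres of some representative of its semi-universal deformation $\mathcal X\to(S,0)$ contain only finitely many isomorphism classes of singularities.

Let $\mathcal L$ be the class of rational singularities whose minimal resolution graph is obtained from the graph of a rational double or triple point by making some (or none) of the weights more negative. These are the taut quasi-homogeneous singularities in Laufer's list [La2]. Stevens [St] conjectured that a singularity is simple if and only if it lies in $\mathcal L$.

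### Previously known results

* **Rational singularities.** Stevens proved that those outside $\mathcal L$ are not simple. Members of $\mathcal L$ were known to be simple if they are quotient singularities [EV], triple points [FN], or quadruple points or sandwiched singularities [St]. Laufer's types III.4–III.9 were open in general.
* **Non-rational singularities.** These were known not to be simple if they are complete intersections [Arn, Gi], have embedding dimension four [FN], or are minimally elliptic [Ka]. Stevens also noted that Laufer's classification handles those whose geometric genus $p_g$ is the least possible for their graph.
* **Rigidity.** A rigid singularity would be simple. So the conjecture contains the old open question of whether rigid normal surface singularities exist; see [St, Gre].

Recent work proves Wahl's conjecture [W2] on equisingular moduli of rational singularities [BPSS, PS1] and reproves Laufer's classification [PS2]. To my knowledge, the rigidity question and both directions of Stevens' conjecture have remained open.

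### New results

Let $\delta_2$ be Watanabe's second plurigenus, recalled in §5.

**Theorem A.** *For a normal surface singularity $X$ the following are equivalent:*

1. *$X$ is simple;*
2. *$X\in\mathcal L$;*
3. *$\delta_2(X)=0$.*

**Theorem B.** *Let $X$ be a normal surface singularity with $p_g(X)>0$.*

1. *There is a non-constant holomorphic arc $\gamma:(\Delta,0)\to(S,0)$ over which the family has a simultaneous resolution and $\sum_{z\in X_{\gamma(t)}}p_g(X_{\gamma(t)},z)=p_g(X)$.*
2. *Every representative of the semi-universal deformation of $X$ contains uncountably many pairwise non-isomorphic non-rational singularities.*

**Corollary C.** *The semi-universal base of every normal surface singularity has positive dimension. In particular, no normal surface singularity is rigid.*

The new content of Theorem A is (1)⇔(2). The equivalence (2)⇔(3) is a tool, and is close to results in [W2, PS1, PS2].

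To prove Theorem B we reglue the minimal resolution along vector fields that fix all functions on the cohomological cycle. Multiplication by one such function, combined with Riemann–Roch, shows that non-trivial regluings exist unless a certain intersection number vanishes. The vanishing case splits into two subcases, and in each we count equations. For Theorem A we add Ishii's semicontinuity of $\delta_2$.

## 2. Quoted results

**(Q1)** The semi-universal deformation exists, and $S\subset\mathbb C^\tau$ with $\tau=\dim T^1_X$ [Gra]. A small representative has normal fibres and is versal at each point of $\mathcal X$ [Bi].

**(Q2)** It is the germ of a flat algebraic family $\mathcal X\to S$ of normal affine surfaces [A1, El]. After étale localisation we may assume that the non-smooth locus is finite over $S$ and that $0$ is the only singular point of the central fibre.

**(Q3)** For such a family, the functor of simultaneous minimal resolutions after base change is represented by a locally quasi-separated algebraic space $R$, locally of finite type over $S$ [A2, Theorem 1]. Minimal resolutions are unique, so $R(\mathbb C)\to S(\mathbb C)$ is bijective. Also, rational singularities are smoothable, over the Artin component [A2].

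**(Q4)** A rational singularity outside $\mathcal L$ is not simple. By successive one-parameter deformations it deforms into a rational singularity whose graph consists of a central vertex and four ends [St, §3].

**(Q5)** Members of $\mathcal L$ are taut, that is, determined by their graphs [La2]. All exceptional curves are smooth and rational, with weights $-b_i\le-2$. By [St, Table 1], the graph is either a chain or a central vertex with three arms satisfying one of the conditions below. Arms are read outwards, and their length does not count the centre.

* (a) The centre has $b\ge3$ (type III.1).
* (b) Two arms have length 1 (III.2).
* (c) One arm has length 1, and the first vertex of another has $b\ge3$ (III.3).
* (d) One arm is a single vertex with $b\ge3$, and another has length 2 (III.4).
* (e) Two arms have lengths 1 and 2. The third has length at most 4, or has $b\ge3$ at one of its first three vertices (III.5–III.9).

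## 3. Deforming the resolution of a non-rational singularity

Let $X$ be an affine representative as in (Q2), with $p_g>0$. Let $Y\to X$ be the minimal resolution, with canonical divisor $K$ and tangent sheaf $\Theta$. This section proves the following.

**Proposition 3.1.** *There is a compatible system of deformations $Y_n$ of $Y$ over $\mathbb C[t]/(t^n)$, not all trivial, with $h^1(\mathcal O_{Y_n})=np_g$.*

Shrinking $X$ does not affect infinitesimal deformations. Two general sections of a very ample bundle on $Y$ have no common zero on the exceptional curve. So we may assume $Y=U_1\cup U_2$, with $U_1$, $U_2$ and $U_{12}=U_1\cap U_2$ affine.

A *cycle* is an effective exceptional divisor. Exceptional curves need not be smooth or meet transversally. We use four standard facts.

* $K\cdot E_i\ge0$ for every irreducible exceptional curve $E_i$, by minimality.
* For a rank two bundle $V$ and a cycle $D$, we have $\chi(V|_D)=-D\cdot(D+K)+c_1(V)\cdot D$.
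* $H^0(\mathcal O_D(D))=0$ for every cycle $D$. To see this, remove a component $E_i$ with $D\cdot E_i<0$ and use induction.
* A connected union of exceptional curves has a *fundamental cycle* $Z$, the least non-zero cycle on it with $Z\cdot E_i\le0$ for all its components. A computation sequence [La1] shows that $h^0(\mathcal O_Z)=1$.

### 3.1. The cycles $A$, $W$ and $H$

Choose a minimal cycle whose structure sheaf has $h^1=p_g$. This is Reid's cohomological cycle [Re]. Write it as $A+A'$, where $A$ is one connected component. Put
$$E=A_{\rm red}=E_1+\dots+E_r,\qquad N=K+A,\qquad \omega_A=\mathcal O_A(N).$$
By minimality and Serre duality, $h^0(\omega_{A-E_i})<h^0(\omega_A)$ for each $i$. Hence a general section of $\omega_A$ restricts non-trivially to every $E_i$. It follows that
$$N\cdot E_i\ge0\text{ for all }i,\qquad\text{and}\qquad \omega_A\cong\mathcal O_A\text{ if all }N\cdot E_i=0. \tag{1}$$

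The ring $B=H^0(\mathcal O_A)$ is local Artinian. Its maximal ideal $\mathfrak n$ consists of the functions vanishing on $E$. Let $W\le A$ be the largest cycle on which all elements of $\mathfrak n$ vanish, and put $H=A-W$. Then $W\ge E$ and
$$\mathfrak n=H^0(\mathcal I),\qquad \mathcal I=\mathcal O(-W)/\mathcal O(-A)=\mathcal O_H(-W).$$
Fix a general $x\in\mathfrak n$. By maximality of $W$, the section $x$ of $\mathcal O_H(-W)$ restricts non-trivially to every component of $H$. So $W\cdot E_i\le0$ for $E_i\le H$.

For $E_i\not\le H$ we have $(N-W)\cdot E_i=(K+H)\cdot E_i\ge0$. Together with (1), this gives
$$(N-W)\cdot E_i\ge0\qquad(1\le i\le r). \tag{2}$$
Define
$$\nu:=2W\cdot N-W\cdot(W-E)=(N-W)\cdot(W-E)+N\cdot(W+E). \tag{3}$$
By (1) and (2), both terms on the right are non-negative.

### 3.2. Regluing

Call $\xi_1,\dots,\xi_m\in\Gamma(U_{12},\Theta(-A'))$ *independent* if their Čech classes in $H^1(Y,\Theta)$ are linearly independent. Put $\Lambda=\mathbb C[[t_1,\dots,t_m]]$ and $\xi=\sum t_j\xi_j$. Gluing the trivial deformations of $U_1$ and $U_2$ by $e^\xi$ gives a formal deformation $\mathcal Y$ of $Y$ over $\Lambda$.

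**Lemma 3.2.** *Let the $\xi_j$ be independent. Suppose that over some quotient $\bar\Lambda$ of $\Lambda$ of positive dimension, $A$ lifts to a relative Cartier divisor $\mathcal A$ in $\mathcal Y$, and every element of $B$ lifts to a function on $\mathcal A$. Then Proposition 3.1 holds.*

*Proof.* Choose a non-constant local homomorphism $\bar\Lambda\to\mathbb C[[t]]$, and let $Y_n$ be the induced deformations.

The gluing is the identity on $A'$, so $A'$ lifts as a trivial deformation. Thus $A+A'$ lifts to a flat divisor $C_n\subset Y_n$, and all its functions lift. Hence $h^0(\mathcal O_{C_n})=n\,h^0(\mathcal O_{A+A'})$. Additivity of $\chi$ gives $h^1(\mathcal O_{C_n})=np_g$. The group $H^1(\mathcal O_{Y_n})$ surjects onto $H^1(\mathcal O_{C_n})$ and has dimension at most $np_g$. So its dimension is exactly $np_g$.

Write $t_j\mapsto c_jt^k+\cdots$ with $(c_j)\ne0$. Modulo $t^{k+1}$ the gluing is $1+t^k\sum c_j\xi_j$. If $Y_{k+1}$ were trivial, this would equal $e^{\alpha_1}e^{-\alpha_2}$ with $\alpha_i\in t\,\Theta(U_i)[t]$. Then $\alpha_1\equiv\alpha_2\pmod{t^k}$, and so $t^k\sum c_j\xi_j\equiv\alpha_1-\alpha_2\pmod{t^{k+1}}$. This contradicts independence. ∎

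### 3.3. The key estimate

Let $V=\Theta(-\log E)$ be the kernel of $\Theta\to\mathcal O_E(E)$. It is reflexive, hence locally free, and $c_1(V)=-(K+E)$. Its sections preserve the ideal of every cycle supported on $E$. Since $H^0(\mathcal O_E(E))=0$, the map $H^1(Y,V)\to H^1(Y,\Theta)$ is injective.

**Lemma 3.3.** *Let $0\le F\le H$ and $D=H-F$. There are $\nu-2W\cdot F$ independent vector fields in $\Gamma(U_{12},V(-D-A'))$.*

*Proof.* Multiplication by $x$ gives a map $\mathcal O_D\to\mathcal O_D(-W)\subset\mathcal O_{D+W}$. It is injective at the generic points of $D$. As $D$ has no embedded points, it is injective. Tensoring with $V$ gives
$$h^0(V|_D)\le h^0(V|_{D+W}).$$
Since $\chi(V|_D)=-D\cdot(D+2K+E)$, we obtain
$$h^1(V|_{D+W})-h^1(V|_D)\ \ge\ W\cdot(2D+W+2K+E)\ =\ \nu-2W\cdot F.$$
So the kernel of $H^1(V|_{D+W})\to H^1(V|_D)$ has at least this dimension.

Represent a basis of this kernel by sections of $V(-D)$ on $U_{12}$. Multiply them by a function on $U_{12}$ that is $1$ on the scheme $A$ and $0$ on the scheme $A'$. This does not change their classes in $H^1(V|_{D+W})$, because $D+W\le A$. They are therefore linearly independent in $H^1(Y,V)$, and hence in $H^1(Y,\Theta)$. ∎

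### 3.4. The case $\nu>0$

Apply Lemma 3.3 with $F=0$. The fields $\xi_j$ preserve $\mathcal O(-A)$, so $A$ lifts over $\Lambda$. They map $\mathcal O(-W)$ into $\mathcal O(-W-H)=\mathcal O(-A)$. So $e^\xi$ fixes every element of $B=\mathbb C\oplus\mathfrak n$. Lemma 3.2 applies with $\bar\Lambda=\Lambda$.

### 3.5. Consequences of $\nu=0$

Assume for the rest of this section that $\nu=0$. By (1)–(3),
$$N\cdot E_i=0,\qquad \omega_A\cong\mathcal O_A,\qquad W\cdot E_i\le0,\qquad W\cdot(W-E)=0. \tag{4}$$

Let $Z$ be the fundamental cycle of $E$. Then $0\le W-Z\le W-E$, so $W\cdot(W-Z)=0$. Hence $(W-Z)^2=-Z\cdot(W-Z)\ge0$, which forces $W=Z$. In particular,
$$h^0(\mathcal O_W)=1. \tag{5}$$

Fix an isomorphism $\omega_A\cong\mathcal O_A$. For $0<C\le A$, it identifies $\omega_C\subset\omega_A$ with the ideal $\mathcal O(C-A)/\mathcal O(-A)$. The induced map $H^1(\omega_C)\to H^1(\mathcal O_A)$ is dual to the restriction $B\to H^0(\mathcal O_C)$.

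### 3.6. The case $\nu=0$ and $W\cdot H<0$

Let $F$ be the reduced sum of those components $E_i\le H$ with $d_i:=-W\cdot E_i>0$. By (4), each of them has multiplicity $1$ in $W$, and hence multiplicity $a_i\ge2$ in $A$. Consider the restriction map
$$\rho:\mathfrak n\longrightarrow\bigoplus_{E_i\le F}H^0(\mathcal O_{E_i}(-W)).$$

**Lemma 3.4.** $\operatorname{rank}\rho<2\sum d_i$.

*Proof.* We have $h^0(\mathcal O_{E_i}(-W))\le d_i+1\le2d_i$. The first inequality is an equality only if $E_i\cong\mathbb P^1$. So if the lemma fails, then every $d_i$ is $1$, every $E_i\le F$ is $\mathbb P^1$, and $\rho$ is surjective.

Assume this. The general element $x$ has one simple zero $q_i$ on each $E_i\le F$, at a smooth point of $E$. On the other components of $H$ the bundle $\mathcal O(-W)$ has degree zero. So $x$ generates $\mathcal I$ away from the points $q_i$.

Choose $E_k\le F$ with $a=a_k$ maximal. Choose $y\in\mathfrak n$ such that $\rho(y)$ is non-zero at $q_k$ and vanishes on all other components of $F$. The quotient $y/x$ is a function on $H$ away from the $q_i$. Since $a\ge2$, we have $y^{a-1}\in H^0(\mathcal I)$. Thus
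$$\phi=(y/x)\,y^{a-1}$$
is a section of $\mathcal I\subset\mathcal O_A$ away from the $q_i$.

For $i\ne k$, the element $y^{a-1}$ vanishes along $E_i$ to order at least $2a-2\ge a_i$. So $\phi$ is zero near $q_i$.

Near $q_k$, choose local parameters with $E_k=\{u=0\}$ and $x=uv$. Then $y$ is $u$ times a unit, so $\phi$ is $u^{a-1}/v$ times a unit. This is a local section of $\omega_{E_k}\subset\mathcal O_A$ with a simple pole.

The residue is non-zero, so this principal part defines a non-zero class in $H^1(\omega_{E_k})$. Its image in $H^1(\mathcal O_A)$ is zero, because $\phi$ has no other pole. But $H^1(\omega_{E_k})\to H^1(\mathcal O_A)$ is injective, being dual to the surjection $B\to\mathbb C$. This is a contradiction. ∎

Lemma 3.3 gives $m=2\sum d_i$ independent fields $\xi_j$ in $V(F-H-A')$. They preserve $\mathcal O(-A)$, so $A$ lifts over $\Lambda$. They map $\mathcal O(-W-F)$ into $\mathcal O(-A)$, so they kill $\ker\rho$. They also satisfy
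$$\xi_j(\mathcal I)\subset\mathcal O(F-A)/\mathcal O(-A)=\omega_F\subset\mathcal I.$$

By (5), the map $H^1(\mathcal I)\to H^1(\mathcal O_A)$ is injective. Since $F\le W$, the map $H^1(\omega_F)\to H^1(\mathcal O_A)$ factors through $H^1(\omega_W)\cong\mathbb C$. So the image of $H^1(\omega_F)$ in $H^1(\mathcal I)$ is spanned by the class of a single cocycle $\eta\in\mathcal I(U_{12})$.

For $f\in\mathfrak n$, we now solve
$$e^\xi f_2-f_1=\varphi_f\,\eta .$$
Here $f_i\in\mathcal I(U_i)[[t_1,\dots,t_m]]$ is to have constant term $f$, and $\varphi_f\in\Lambda$ is to have constant term $0$. We proceed degree by degree. The degree $k$ part of $(e^\xi-1)f_2$ depends only on lower terms of $f_2$, and its coefficients lie in $\omega_F(U_{12})$. Each coefficient is therefore a Čech coboundary of $\mathcal I$ plus a multiple of $\eta$. This gives the degree $k$ parts of $f_1$, $f_2$ and $\varphi_f$.

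So $f$ lifts over $\Lambda/(\varphi_f)$. Let $\bar\Lambda$ be the quotient of $\Lambda$ by the $\varphi_f$, where $f$ runs through a basis of a complement of $\ker\rho$ in $\mathfrak n$. All of $B$ lifts over $\bar\Lambda$. By Lemma 3.4, $\dim\bar\Lambda\ge m-\operatorname{rank}\rho\ge1$. Lemma 3.2 applies.

### 3.7. The case $\nu=0$ and $W\cdot H=0$

Now $2\chi(\mathcal O_W)=W\cdot H=0$, so $h^1(\mathcal O_W)=1$. This is the elliptic case. The next lemma is a version of known facts on elliptic sequences [Ya, Ne].

**Lemma 3.5.** $B=\mathbb C[x]/(x^p)$ *with* $1\le p\le r$.

*Proof.* Put $p=\dim B$. The bundle $\mathcal O_H(-W)$ has degree zero on each component of $H$, so $x$ trivialises it. Hence $\mathfrak n=xH^0(\mathcal O_H)$ and $h^0(\mathcal O_H)=p-1$. The kernel of $B\to H^0(\mathcal O_H)$ is $H^0(\omega_W)$, which has dimension one. So this map is onto, $\mathfrak n=xB$, and $B=\mathbb C[x]/(x^p)$.

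It remains to show that $A\le rW$, since then $x^r=0$. We prove the following by induction on $s$: if a cycle $C$ on $E$ has $s$ irreducible components and $(K+C)\cdot E_i=0$ for all $E_i\le C$, then $C\le sW$.

Suppose $C\ne0$. Let $Z'$ be the fundamental cycle of a connected component of its support. Both $C$ and $W$ have non-positive degree on the components of $C$. Hence $Z'\le C$ and $Z'\le W$. Therefore $h^1(\mathcal O_{Z'})\le1$, and
$$0\le2\chi(\mathcal O_{Z'})=Z'\cdot(C-Z').$$
Since $Z'\cdot E_i\le0$ for $E_i\le C$, we get $Z'\cdot E_i=0$ for all $E_i\le C-Z'$. So $C-Z'$ satisfies the hypothesis. It has fewer components than $C$ because $Z'^2<0$. By induction, $C\le(s-1)W+Z'\le sW$. ∎

Choose $\xi_1,\dots,\xi_m\in\Gamma(U_{12},\Theta(-A'))$ representing a basis of $H^1(\Theta|_A)$. They are independent. By (4),
$$\Theta|_A\cong\Omega^1_Y(-K)|_A\cong\Omega^1_Y(A)/\Omega^1_Y.$$
If $u_i$ is a local equation of $E_i$, the class of $du_i/u_i$ is a well-defined global section of the last sheaf. These $r$ sections are linearly independent, as their residues show. Since $\chi(\Theta|_A)=A^2$, we get
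$$m\ge r-A^2.$$

The problem of lifting $A$ inside $\mathcal Y$ has relative tangent space $H^0(\mathcal O_A(A))=0$. Its obstruction space is $H^1(\mathcal O_A(A))$, of dimension $-A^2$. By the standard theory of the relative Hilbert functor [Ko, §I.2], it is pro-represented by a quotient $\Lambda_1$ of $\Lambda$ by at most $-A^2$ equations. So $\dim\Lambda_1\ge r$.

Let $\mathcal A$ be the lifting of $A$ over $\Lambda_1$. By Grothendieck's existence theorem we may regard it as a flat projective curve over $\Lambda_1$. Its cohomology is computed, compatibly with base change, by a map
$$\Phi:B\otimes\Lambda_1\to H^1(\mathcal O_A)\otimes\Lambda_1$$
whose entries lie in the maximal ideal $\mathfrak m$ of $\Lambda_1$. Let $J$ be the ideal generated by these entries, and put $\bar\Lambda=\Lambda_1/J$. All of $B$ lifts over $\bar\Lambda$.

Modulo $\mathfrak mJ$, the map $\Phi$ induces the connecting homomorphism of the square-zero extension
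$$0\to\mathcal O_A\otimes J/\mathfrak mJ\to\mathcal O_{\mathcal A}/\mathfrak mJ\,\mathcal O_{\mathcal A}\to\mathcal O_{\mathcal A}/J\mathcal O_{\mathcal A}\to0.$$
This homomorphism sends a function to the differences of its local lifts, so it is a $\Lambda_1$-linear derivation. Its target is killed by $\mathfrak m$, so it factors through $B$. The entries of $\Phi$ span $J/\mathfrak mJ$. We therefore obtain an injection
$$(J/\mathfrak mJ)^*\hookrightarrow\operatorname{Der}_{\mathbb C}\big(B,H^1(\mathcal O_A)\big).$$

By duality and Lemma 3.5, $H^1(\mathcal O_A)\cong B^*\cong B$ as $B$-modules. The derivations of $\mathbb C[x]/(x^p)$ form a space of dimension $p-1$. So $J$ needs at most $p-1$ generators, and
$$\dim\bar\Lambda\ge r-(p-1)\ge1.$$
Lemma 3.2 applies.

Since $\nu\ge0$ and $W\cdot H\le0$, the three cases are exhaustive. This proves Proposition 3.1. ∎

## 4. Proofs of Theorem B and Corollary C

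**Proof of Theorem B(1).** Take $Y_n$ as in Proposition 3.1. Since $h^1(\mathcal O_{Y_n})=np_g$, the sequences
$$0\to\mathcal O_Y\to\mathcal O_{Y_{n+1}}\to\mathcal O_{Y_n}\to0$$
remain exact on global sections. So the schemes $X_n=\operatorname{Spec}H^0(\mathcal O_{Y_n})$ form a flat formal deformation of $X$, simultaneously resolved by the $Y_n$. This is Wahl's blowing down [W1].

By versality we obtain a formal arc in the space $R$ of (Q3), centred at the point $r_0$ over $0\in S$. If $\dim_{r_0}R=0$, this arc would be constant, because $\mathbb C[[t]]$ is reduced. All the $Y_n$ would then be trivial. Hence $\dim_{r_0}R>0$.

Choose a non-constant holomorphic arc through $r_0$ in an étale chart of $R$. Its image $\gamma$ in $S$ is non-constant by (Q3). Let $\pi:\mathcal Y_\Delta\to\mathcal X_\Delta$ be the corresponding simultaneous resolution.

The sheaf $R^1\pi_*\mathcal O$ has support finite over $\Delta$. It commutes with restriction to fibres, since $R^2\pi_*=0$. Every function on $Y$ comes from $X$, and so it lifts to $\mathcal Y_\Delta$. Hence $t$ is a non-zero-divisor on $R^1\pi_*\mathcal O$. After shrinking $\Delta$, the direct image of this sheaf on $\Delta$ is thus free of rank $p_g$. This proves the formula for the genera. ∎

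The next lemma is well known (compare [HM]). We include a proof.

**Lemma 4.1.** *Let $(X_t,0)$, $t\in\Delta$, be a deformation with a section. Suppose $(X_{t_k},0)\cong(X_{t_0},0)$ for a sequence $t_k\to t_0$ with $t_k\ne t_0$. Then the Kodaira–Spencer class at $t_0$ vanishes in $T^1_{X_{t_0},0}$.*

*Proof.* Let $f_t:(\mathbb C^e,0)\to(\mathbb C^l,0)$ be equations of the family. Isomorphic fibres have contact equivalent equations.

For each $n$, the contact orbit of the jet $j^nf_{t_0}$ is a smooth locally closed algebraic variety. By the identity theorem, the curve $t\mapsto j^nf_t$ lies in its closure. So it lies in the orbit for $t$ near $t_0$. Therefore
$$\partial_tf_t|_{t_0}\in\Big\langle\frac{\partial f_{t_0}}{\partial z_1},\dots,\frac{\partial f_{t_0}}{\partial z_e}\Big\rangle+(f_{t_0})\,\mathcal O^l+(z)^{n+1}\mathcal O^l$$
for all $n$. By Krull's intersection theorem the last summand can be dropped. This says that the Kodaira–Spencer class is zero. ∎

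**Proof of Theorem B(2).** Shrink the given representative so that (Q1) holds. Among the non-rational singularities in its fibres, choose one, $X'$, with $\dim T^1$ minimal. By openness of versality, every singularity in a small representative of the semi-universal deformation of $X'$ occurs in the given representative.

So we may replace $X$ by $X'$. Then every non-rational singularity in the family has $\dim T^1\ge\tau:=\dim T^1_X$.

Take $\gamma$ as in part (1). After a finite base change, a branch of the support of $R^1\pi_*\mathcal O$ gives a section $z(t)$ such that $(X_{\gamma(t)},z(t))$ is non-rational. By versality, the Kodaira–Spencer map
$$T_{\gamma(t)}S\to T^1_{X_{\gamma(t)},z(t)}$$
is surjective. Its source has dimension at most $\tau$, since $S\subset\mathbb C^\tau$. Its target has dimension at least $\tau$. So it is bijective.

For small $t\ne0$ we have $\gamma'(t)\ne0$. The family $(X_{\gamma(t)},z(t))$ therefore has non-zero Kodaira–Spencer class at every small $t\neq0$. By Lemma 4.1, each isomorphism class occurs only on a discrete, hence countable, subset of the punctured disc. So uncountably many classes occur. ∎

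**Proof of Corollary C.** If $p_g>0$, apply Theorem B(1). If $p_g=0$, the singularity is smoothable by (Q3). ∎

## 5. The second plurigenus

From now on, $(Y,E)\to(X,0)$ is a good resolution of a small Stein representative, and $E$ is the whole reduced exceptional divisor. Following Watanabe [Wat], put
$$\delta_2(X)=\dim H^0(Y\setminus E,2K)/H^0(Y,2K+E).$$
This is independent of the good resolution. It vanishes if and only if every bicanonical form on $X\setminus0$ has at most simple poles along $E$.

**Lemma 5.1.** *If $X\in\mathcal L$, then $\delta_2(X)=0$.*

*Proof.* We work on the minimal resolution. Suppose a bicanonical form $\theta$ has a multiple pole. Let $p_i$ be the maximum of $1$ and the pole order of $\theta$ along $E_i$.

If $p_i\ge2$, then $\theta$ restricts to a non-zero section of $2K+\sum p_jE_j$ on $E_i$. Taking degrees, and writing $j\sim i$ for adjacency, we get
$$\sum_{j\sim i}p_j\ \ge\ 2p_i+(b_i-2)(p_i-2)\qquad\text{whenever }p_i\ge2. \tag{6}$$

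Consider an arm $E_1,\dots,E_\ell$ attached to the centre $E_0$. Put $p_{\ell+1}=0$ and $d_k=p_{k-1}-p_k$. For $1\le k\le\ell$ with $p_k\ge2$, inequality (6) reads
$$d_k\ge d_{k+1}+(b_k-2)(p_k-2). \tag{7}$$
If $m$ is the last index with $p_m\ge2$, descending induction gives $d_1\ge\dots\ge d_{m+1}\ge1$. In particular $p_0\ge2$. If the graph is a chain, the same argument applies with $p_0=0$ and gives a contradiction.

So the graph has three arms and $n:=p_0\ge2$. On each arm, $d:=d_1$ is at least $1$. It is the largest of the $d_k$, because $d_k\le1$ for $k>m+1$. We obtain three bounds.

* Since $n=\sum_k d_k$, we have $d\ge n/(\ell+1)$.
* If $b_k\ge3$, then $p_k\le d+1$, by (7) or because $p_k=1$. As $n\le kd+p_k$, this gives $d\ge(n-1)/(k+1)$.
* If $\ell=1$ and $b_1\ge3$, then likewise $d\ge2p_1-2$. As $n=d+p_1$, this gives $d\ge2(n-1)/3$.

Let $\sigma$ be the sum of the three numbers $d$. At the centre, (6) gives
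$$3\le\sigma\le n-(b_0-2)(n-2)\le n.$$
In case (a) of (Q5) this forces $\sigma\le2$, a contradiction. In the other cases we have the following bounds.

| Case | Lower bound for $\sigma$ |
|---|---|
| (b) | $n/2+n/2+1$ |
| (c) | $n/2+(n-1)/2+1$ |
| (d) | $2(n-1)/3+n/3+1$ |
| (e), first alternative | $n/2+n/3+n/5$ |
| (e), second alternative | $\lceil n/2\rceil+n/3+(n-1)/4$ |

Each exceeds $n$ for $n\ge3$, which is again a contradiction. ∎

The next lemma is a special case of Ishii's semicontinuity theorem [Is]. We give a short proof. It uses vanishing in the style of [EV], with an iteration like that of the $L^{2/m}$ extension theorem in [BP].

**Lemma 5.2.** *Let $\mathcal X\to\Delta$ be a one-parameter deformation of $X$, and suppose $\delta_2(X)=0$. Then all singularities of nearby fibres have $\delta_2=0$.*

*Proof.* The threefold $\mathcal X$ is normal. Let $\Sigma$ be the non-smooth locus of the family; it is finite over $\Delta$. Let $\mathcal M$ be the reflexive sheaf $\mathcal O_{\mathcal X}(2(K_{\mathcal X}+X))$. Its sections restrict to bicanonical forms on the smooth loci of the fibres.

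Fix a projective resolution $\mathcal Y\to\mathcal X$ that is an isomorphism outside $\Sigma$, and for which the reduced preimage $\mathcal E$ of $\Sigma$ is a simple normal crossing divisor. Let $X'$ be the strict transform of $X$. Let $\mathcal M'\subset\mathcal M$ be the coherent subsheaf of sections having at most simple poles along $\mathcal E$, as sections of $2(K_{\mathcal Y}+X')$.

*Claim: $\mathcal M=\mathcal M'+t\mathcal M$ at $0$.*

Let $\theta$ be a germ of $\mathcal M$. We may assume $\theta|_X\ne0$, since otherwise $\theta\in t\mathcal M$. Take a projective resolution $h:\mathcal W\to\mathcal X$ dominating $\mathcal Y$, and let $X''$ be the strict transform of $X$. Let $D$ be the divisor of $\theta$ as a meromorphic section of $2(K_{\mathcal W}+X'')$. It does not contain $X''$. We choose $h$ so that $X''$, $D$ and the exceptional divisor together have simple normal crossing support. Put
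$$L=2(K_{\mathcal W}+X'')-\lfloor D/2\rfloor.$$
Then $L-X''\sim_{\mathbb Q}K_{\mathcal W}+\{D/2\}$. Relative Kawamata–Viehweg vanishing, in its analytic form [Na], gives $R^1h_*\mathcal O(L-X'')=0$. So sections of $L|_{X''}$ extend to $\mathcal W$ over a neighbourhood of $0$.

The divisor of $\theta|_X$ on $X''$ is $D|_{X''}$. Since $\delta_2(X)=0$, each of its coefficients $c$ is at least $-1$. Hence $c\ge\lfloor c/2\rfloor$. By the normal crossing assumption, rounding down commutes with restriction to $X''$. So $\theta|_X$ is a section of $L|_{X''}$.

It therefore extends to a form $\theta'$ with divisor at least $\lfloor D/2\rfloor$. The negative part of $D$ is exceptional, so $\theta'\in\mathcal M$. Also $\theta-\theta'\in t\mathcal M$. Passing from $\theta$ to $\theta'$ replaces a pole order $q\ge0$ along a component of $\mathcal E$ by at most $\lceil q/2\rceil$. After finitely many repetitions we reach a section of $\mathcal M'$. This proves the claim.

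By Nakayama's lemma, $\mathcal M=\mathcal M'$ near $0$.

A reflexive sheaf on a normal threefold has depth $3$ outside a discrete set. So for small $t\ne0$, the sheaf $\mathcal M|_{X_t}$ is reflexive. Every bicanonical form on a punctured neighbourhood of a point of $X_t$ is thus the restriction of a local section of $\mathcal M=\mathcal M'$. By generic smoothness, the fibre $\mathcal Y_t$ is a good resolution of $X_t$, with reduced exceptional divisor $\mathcal E|_{\mathcal Y_t}$. So the form has at most simple poles. ∎

## 6. Proof of Theorem A

**(1)⇒(2).** By Theorem B(2), a simple singularity is rational. By (Q4), it lies in $\mathcal L$.

**(2)⇒(3).** This is Lemma 5.1.

**(3)⇒(2).** We have $p_g=\dim H^0(Y\setminus E,K)/H^0(Y,K)$ by [La1]. The square of a 2-form with a pole has a multiple pole. So $\delta_2(X)=0$ implies that $X$ is rational.

Suppose $X\notin\mathcal L$. By (Q4) and Lemma 5.2, there is a rational singularity with $\delta_2=0$ whose graph has a centre $E_0$ and four ends $E_1,\dots,E_4$. On its minimal resolution, $2K+E+E_0$ has degree $0$ on $E_0$ and degree $b_i-2\ge0$ on each end.

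On a resolution of a rational singularity, a line bundle with non-negative degrees on all exceptional curves is globally generated [Li, Theorem 12.1]. So some bicanonical form has a double pole along $E_0$. This contradicts $\delta_2=0$.

**(2)⇒(1).** Take the algebraic family $f:\mathcal X\to S$ of (Q2), with non-smooth locus $\Sigma$. Resolve the geometric generic fibres over the components of $\Sigma$, spread out, and apply Noetherian induction. This partitions $\Sigma$ into finitely many locally closed subsets. On each, the minimal good resolution graph of $(X_{f(z)},z)$ is constant.

A small neighbourhood of $0$ meets only strata with $0$ in their closure. For each such stratum there is an arc through $0$ whose other points lie in the stratum. By Lemmas 5.1 and 5.2, the singularities along this arc near $0$ have $\delta_2=0$. By (3)⇒(2) they lie in $\mathcal L$, and so they are taut by (Q5).

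Hence each of these finitely many strata carries a single isomorphism class, and $X$ is simple. ∎
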